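# Localization of finitely many interacting particles on $\mathbb Z$ at every disorder and every interaction strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ interacting quantum particles on $\mathbb Z$ in a potential whose values are independent and have uniformly bounded densities. We prove spectral and dynamical localization at all energies, for every $N$, without assuming that the disorder is large or the interaction is weak. For finite-range or exponentially decaying interactions the decay is exponential. For interactions that decay like any positive power of the distance, including the Coulomb interaction, it is stretched exponential. The dynamical bounds hold in the symmetrized distance between configurations. The main step is a martingale argument combined with analytic continuation of one potential value to infinity.

## 1. Introduction

### 1.1 The theorem

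For a configuration $x=(x_1,\dots,x_N)\in\mathbb Z^N$, let $\min x$ and $\max x$ be its smallest and largest coordinates. Put
$$|x|=\max_j|x_j|,\qquad \operatorname{diam}x=\max x-\min x,\qquad d_S(x,y)=\min_{\pi\in S_N}\max_j|x_j-y_{\pi(j)}|.$$
Write $x\sim y$ if $\sum_j|x_j-y_j|=1$, and let $(T\phi)(x)=\sum_{y\sim x}\phi(y)$. We study the self-adjoint operator
$$H=T+\sum_{j=1}^N V_{x_j}+U(x)\qquad\text{on }\ell^2(\mathbb Z^N)$$
under two assumptions.

**(V)** The real random variables $V_a$, $a\in\mathbb Z$, are independent and have densities bounded by a constant $K<\infty$.

**(U)** The interaction is real and deterministic, and
$$U(x)=\sum_{J\subset\{1,\dots,N\},\ |J|\ge2}U_J(x_J),\qquad |U_J(x_J)|\le w(\operatorname{diam}x_J).$$
Here $x_J=(x_j)_{j\in J}$ and, for some $A,\alpha>0$, either
$$\textbf{(E)}\quad w(r)=Ae^{-\alpha r}\qquad\text{or}\qquad \textbf{(P)}\quad w(r)=A(1+r)^{-\alpha}.$$

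The constants $K$ and $A$ may be arbitrarily large, and $\alpha$ arbitrarily small. No translation invariance is assumed.

A *box* is a product of $N$ finite intervals of $\mathbb Z$. For finite $X\subset\mathbb Z^N$, let $H_X$ be the compression of $H$ to $\ell^2(X)$, and let $G_X(x,y;E)=\langle\delta_x,(H_X-E)^{-1}\delta_y\rangle$. The eigenfunction correlator is
$$Q_I(x,y)=\sup_{\varphi\text{ Borel},\ |\varphi|\le1}\big|\langle\delta_x,\varphi(H)1_I(H)\delta_y\rangle\big|.$$
It dominates $\sup_t|\langle\delta_x,e^{-itH}1_I(H)\delta_y\rangle|$.

**Theorem 1.** *Assume (V) and (U). There are constants $C,c>0$ and $\zeta\in(0,1]$, depending only on $N,K,w$, with $\zeta=1$ in case (E), such that the following hold.*

*(a) For every box $X$, all $x,y\in X$ and every $E\in\mathbb R$,*
$$\mathbb E|G_X(x,y;E)|^{1/2}\le Ce^{-c|x-y|^\zeta}.$$

*(b) Almost surely $H$ has pure point spectrum, and every eigenfunction satisfies $|\psi(y)|\le C_\psi e^{-c|y|^\zeta}$ for some $C_\psi<\infty$.*

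*(c) For every bounded interval $I$ and all $x,y$,*
$$\mathbb E\,Q_I(x,y)\le C(1+|I|)\,e^{-c\,d_S(x,y)^\zeta}.$$
*If also $\sup_a\mathbb E|V_a|^\kappa<\infty$ for some $\kappa>0$, then $\mathbb E\,Q_{\mathbb R}(x,y)\le C'e^{-c'd_S(x,y)^\zeta}$ for some $C',c'>0$.*

If $U$ is permutation symmetric, (b) and (c) pass to bosons and fermions by restriction to invariant subspaces.

### 1.2 Previous results and what is new

Chulaevsky and Suhov [1, Theorem 1.1] proved pure point spectrum with exponentially decaying eigenfunctions for two bosons or fermions on $\mathbb Z$. They assumed a bounded finite-range interaction, an i.i.d. potential $gV$ with a bounded analytic density $f$, and **large** $|g|$.

Their operator is the symmetric or antisymmetric restriction of ours with $N=2$ and $K=\|f\|_\infty/|g|$. Theorem 1 therefore gives their conclusion for **every** $g\neq0$, without analyticity.

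The main later results are the following.

* Localization at large disorder holds for every $N$ and in every dimension (Chulaevsky–Suhov [2], Aizenman–Warzel [3], Klein–Nguyen [5]).
* For finite-range interactions, Aizenman and Warzel [3] proved exponential dynamical localization at all energies in regimes of strong disorder or weak interaction. On $\mathbb Z$ they allow any disorder, provided the interaction is below a threshold depending on the disorder and on $N$. Ekanga [6] also treats weak interactions on $\mathbb Z$, and low energies.
* The bounds of [3] use the Hausdorff pseudo-distance, which vanishes between $(a,a,b)$ and $(a,b,b)$. Bounds in $d_S$ are known at large disorder under further regularity assumptions on the distribution [7, 8, 9].
* Infinite-range interactions with sufficiently fast decay are treated in perturbative regimes in [8, 10]. Aizenman and Warzel list Coulomb interactions among the remaining challenges in [4, Section 4].

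Two recent all-disorder theorems concern a single particle, on $\mathbb Z^2$ [11] and on $\mathbb Z$ with power-law hopping [12]. The first requires independent potential values at all points of $\mathbb Z^2$, so it does not cover $V_{x_1}+V_{x_2}$. We use neither.

To my knowledge, Theorem 1 is new in three respects.

1. It imposes no condition on the strength of the disorder or of the interaction. This is new already for two particles with on-site interaction and a uniformly distributed potential, the model of Shepelyansky [13].
2. It covers every power-law interaction, including the Coulomb interaction.
3. It gives decay in $d_S$ for arbitrary bounded densities.

The theorem is one-dimensional and does not cover singular distributions. Its constants depend on $N$, so it makes no claim about positive particle density.

### 1.3 Method

We prove (a) by induction on $N$. As in [2, 3], spread-out configurations are controlled by the induction hypothesis (Section 3). It remains to show that a tight cluster of all $N$ particles cannot travel. This is where earlier proofs use a small parameter.

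Our replacement is in Section 4. The Cayley transform of $G_X(x,x;E)$ is bounded. If the $V_a$ are revealed from left to right, most increments of its martingale are therefore small. Its conditional expectation at step $a$ is also a bounded holomorphic function of $V_a$. We show that if this function is nearly constant under the law of $V_a$, then it is close to its value at $V_a=\infty$, where the line is cut at $a$. This gives slow but uniform decay of the Green function.

A doubling inequality, modelled on the one in [3], upgrades this to (a) in Section 5. Section 6 deduces (b) and (c). It combines an elementary comparison of two spectra with an argument going back to Elgart, Tautenhahn and Veselić [14] and, for several particles, to Chulaevsky [7].

**Conventions.** Constants $C,c>0$ and all "large enough" thresholds depend only on $N,K,w$, unless stated otherwise. They may change from line to line. We write $B_R(x)=\{z:|z-x|\le R\}$. In Sections 2–5 the real energy $E$ is fixed and omitted, and
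$$\tau_X(x,y)=\mathbb E|G_X(x,y)|^{1/2}.$$
We often use $|\sum_i t_i|^{1/2}\le\sum_i|t_i|^{1/2}$.

## 2. Resolvent identities and an a priori bound

For finite $Y\subset\mathbb Z^N$, $\det(H_Y-E)$ is a polynomial in finitely many $V_a$. It is nonzero, as one sees by setting all $V_a$ equal to a large number. So almost surely all the matrices $G_Y=(H_Y-E)^{-1}$ exist. They are real and symmetric, and we extend them by zero outside $Y$.

If $x\in Z\subset Y$ and $y\in Y\setminus Z$, the resolvent identity gives
$$G_Y(x,y)=-\sum_{\substack{u\in Z,\ u'\in Y\setminus Z\\ u\sim u'}}G_Z(x,u)\,G_Y(u',y).\tag{1}$$
For distinct $x,y\in Y$, block inversion gives
$$G_Y(x,y)^2=G_Y(y,y)\big(G_Y(x,x)-G_{Y\setminus\{y\}}(x,x)\big).\tag{2}$$

Fix a site $a\in\mathbb Z$ and let $n_a(z)=\#\{j:z_j=a\}$. Then $H$ depends on $V_a$ only through the term $V_an_a$. Put
$$Y_a=\{z\in Y:n_a(z)\ge1\},\qquad Y'=Y\setminus Y_a,$$
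and let $P$ be the projection onto $\ell^2(Y_a)$. The Schur complement formula gives
$$PG_YP=n_a^{-1/2}(S+V_a)^{-1}n_a^{-1/2}\quad\text{on }\ell^2(Y_a),\tag{3}$$
where $S$ is real symmetric and does not depend on $V_a$. It also gives, for $x,y\in Y'$,
$$G_Y(x,y)=G_{Y'}(x,y)+\big\langle PTG_{Y'}\delta_x,\ G_Y\,PTG_{Y'}\delta_y\big\rangle.\tag{4}$$

Let $Y^{<a}=\{z\in Y:\max z<a\}$ and $Y^{>a}=\{z\in Y:\min z>a\}$. A particle cannot pass $a$ without occupying it. Hence neither set is joined by an edge to the rest of $Y'$, and
$$G_{Y'}\delta_x=G_{Y^{<a}}\delta_x\quad(x\in Y^{<a}),\qquad G_{Y'}\delta_y=G_{Y^{>a}}\delta_y\quad(y\in Y^{>a}).\tag{5}$$

For $\Lambda\subset\mathbb Z$, let $\mathbb P_\Lambda$ and $\mathbb E_\Lambda$ denote probability and expectation conditional on $(V_a)_{a\notin\Lambda}$. The next lemma is a version of the a priori bound in [3]. It uses no property of $U$.

**Lemma 2.** *Let $Y$ be finite. If $x,y\in Y$ each have a particle in $\Lambda$, then for $t>0$ and $0<s<1$,*
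$$\mathbb P_\Lambda(|G_Y(x,y)|>t)\le 9K/t,\qquad \mathbb E_\Lambda|G_Y(x,y)|^s\le C_s.$$
*If every configuration in $Y$ has a particle in $\Lambda$, then*
$$\mathbb P_\Lambda(\|G_Y\|>t)\le 9K|Y|^3/t.$$

*Proof.* Suppose $x$ has a particle at $a\in\Lambda$. By (3),
$$G_Y(x,x)=\sum_k \frac{p_k}{s_k+V_a},\qquad p_k\ge0,\quad \sum_k p_k\le1,$$
where $p_k$ and $s_k\in\mathbb R$ do not depend on $V_a$. Boole's identity states that the set $\{v\in\mathbb R:|\sum_k p_k/(s_k+v)|>t\}$ has Lebesgue measure $2\sum_k p_k/t$. Thus $\mathbb P_\Lambda(|G_Y(x,x)|>t)\le2K/t$.

If $x\ne y$ and $|G_Y(x,y)|>t$, one of the three diagonal entries in (2) exceeds $t/\sqrt2$ in modulus. This has conditional probability at most $6\sqrt2K/t\le 9K/t$.

Integrating the tail gives the moment bound. The last assertion follows from $\|G_Y\|\le|Y|\max_{x,y}|G_Y(x,y)|$ and a union bound. ∎

## 3. Spread-out configurations

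In Sections 3–5 we assume that Theorem 1(a) holds for all particle numbers below $N$, with a common exponent $\zeta_0$ that equals $1$ in case (E). For $N=1$ nothing is assumed.

**Proposition 3.** *There is $\zeta\in(0,1]$, equal to $1$ in case (E), such that for every box $X$, all $x,y\in X$ and $r\ge0$,*
$$\tau_X(x,y)\le Ce^{-cr^\zeta}\quad\text{if }|x-y|\ge r\text{ and }\max(\operatorname{diam}x,\operatorname{diam}y)\ge r.$$

*Proof.* By symmetry assume $\operatorname{diam}x\ge r$. By Lemma 2 we may assume that $r$ is large. In particular $N\geq2$.

Some gap between consecutive particles of $x$ has length at least $r/N$. Let $J$ label the particles to its left. Define $H^0$ by deleting all interaction terms that involve particles of both $J$ and $J^c$, and write $G^0$ for its Green functions.

Let $R\le r/(4N)$ be a positive integer, chosen below, and put $B=X\cap B_R(x)$. Within $B$, the two groups of particles range over two sets of sites at distance at least $r/(2N)$ from each other. So for every box $Z\subset B$,
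$$\|H_Z-H_Z^0\|\le2^Nw\big(r/(2N)\big).\tag{6}$$
Moreover,
$$\mathbb E|G^0_Z(z,u)|^{1/2}\le C|B|e^{-c|z-u|^{\zeta_0}}\qquad(z,u\in Z).\tag{7}$$
To see (7), write $Z=Z_J\times Z_{J^c}$. Then $H_Z^0=H_{Z_J}\otimes1+1\otimes H_{Z_{J^c}}$, and the two subsystem operators are independent. Suppose $|z-u|=|z_J-u_J|$; the other case is the same. If $(\lambda_k,\phi_k)$ is a real orthonormal eigensystem of $H_{Z_{J^c}}$, then
$$G_Z^0(z,u;E)=\sum_k\phi_k(z_{J^c})\phi_k(u_{J^c})\,G_{Z_J}(z_J,u_J;E-\lambda_k).$$
Condition on the second subsystem and apply the induction hypothesis, which is uniform in the energy. This proves (7).

Let $\Gamma=\max\{|G_B(x,u)|:u\in B,\ |u-x|=R\}$, with $\max\emptyset=0$. We shall choose $R$ so that
$$\mathbb P\big(\Gamma>Ce^{-cr^\zeta}\big)\le Ce^{-cr^\zeta}.\tag{8}$$

This suffices. Since $y\notin B$, (1) bounds $|G_X(x,y)|$ by $\Gamma$ times a sum of at most $2N|B|\le Cr^N$ terms $|G_X(u',y)|$. By (8) and Lemma 2, $\mathbb P(|G_X(x,y)|>\theta)\le\theta$ for some $\theta$ of the form $Ce^{-cr^\zeta}$. Using Lemma 2 again,
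$$\tau_X(x,y)\le\sqrt\theta+\int_0^\infty\min(\theta,9K/t)\frac{dt}{2\sqrt t}\le C\sqrt\theta.$$

**Proof of (8) in case (E).** Take $R=\lfloor r/(4N)\rfloor$. By Lemma 2, outside an event of probability $Ce^{-cr}$, both $\|G_B\|$ and $\|G_B^0\|$ are at most $e^{\alpha r/(8N)}$. Then (6) and the resolvent identity give $\|G_B-G_B^0\|\le Ce^{-\alpha r/(4N)}$. Now (7), Markov's inequality and a union bound give (8) with $\zeta=1$.

**Proof of (8) in case (P).** Set
$$\delta=\frac{\min(\alpha,1)}{50N},\qquad \ell=\lfloor r^\delta\rfloor,\qquad R=20\ell^3,\qquad \varepsilon=r^{-\alpha/4}.$$
Then $|B|\le Cr^{3N\delta}$ and $12N\delta<\alpha/4$. So for large $r$,
$$R\le \frac r{4N},\qquad 2^Nw\big(r/(2N)\big)\le\varepsilon^3,\qquad 6N|B|\varepsilon\le\tfrac12,\qquad 9K|B|^4\varepsilon\le\tfrac12.\tag{9}$$
For $z\in B$ put $Z(z)=B\cap B_\ell(z)$. Call $z$ *resonant* if $\|G^0_{Z(z)}\|>1/\varepsilon$. Define the shells
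$$\mathcal S_i=\big\{z\in B:\big||z-x|-10i\ell^2\big|\le\ell^2\big\},\qquad i=1,\dots,\ell.$$

*Step 1: with probability at least $1-2^{-\ell/N^2}$, some shell has no resonant point.*

Call a sequence $z^1,\dots,z^k$ in $B$ *fresh* if each $z^m$ has a particle at distance greater than $2\ell$ from all particles of $z^1,\dots,z^{m-1}$. Fix such a sequence, and let $\Lambda_m$ be the set of sites within distance $\ell$ of that particle of $z^m$.

Every configuration in $Z(z^m)$ has a particle in $\Lambda_m$. Whether $z^1,\dots,z^{m-1}$ are resonant does not depend on the potential in $\Lambda_m$. By Lemma 2 and successive conditioning, all $k$ points are resonant with probability at most $(9K|B|^3\varepsilon)^k$. There are at most $|B|^k$ sequences. By (9), a fresh sequence of $k$ resonant points therefore exists with probability at most $2^{-k}$.

Now suppose every shell contains a resonant point. Take a fresh sequence of resonant points of maximal length $k$. Its members occupy at most $Nk$ sites. By maximality, every particle of every resonant $z$ is within $2\ell$ of one of these sites.

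Since $|z-x|=|z_j-x_j|$ for some $j$, the number $|z-x|$ is then within $2\ell$ of one of at most $N^2k$ numbers $|p-x_j|$, with $p$ an occupied site. For points in different shells the values of $|z-x|$ differ by at least $8\ell^2>4\ell$. Hence $k\ge\ell/N^2$. Step 1 follows by applying the probability bound to length $\lceil \ell/N^2\rceil$.

*Step 2: decay across a shell without resonant points.*

Put $B^i=X\cap B_{10i\ell^2-1}(x)$. By Step 1, (7) and Lemma 2, the following hold outside an event of probability $Ce^{-c\ell^{\zeta_0}}$:

* some shell $\mathcal S_i$ has no resonant point;
* $|G^0_{Z(z)}(z,q)|\le\varepsilon$ for all $z\in B$ and $q\in Z(z)$ with $|q-z|=\ell$;
* $\|G_B\|,\|G_{B^1}\|,\dots,\|G_{B^\ell}\|$ are all at most $2^{\ell/4}$.

Assume these three properties. Fix $u\in B$ with $|u-x|=R$, and let $z\in\mathcal S_i$. By (6), (9) and a Neumann series, $\|G_{Z(z)}-G^0_{Z(z)}\|\le2\varepsilon$. So $|G_{Z(z)}(z,q)|\le3\varepsilon$ when $|q-z|=\ell$. Since $u\notin Z(z)$, (1) and (9) give
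$$|G_B(z,u)|\le\tfrac12\max_{|z'-z|\le\ell+1}|G_B(z',u)|.$$
If $|z-x|=10i\ell^2$, we can apply this $\ell$ times, because $(\ell-1)(\ell+1)\le\ell^2$. For such $z$ we obtain $|G_B(z,u)|\le2^{-\ell}\|G_B\|$. Finally, (1) for $B^i\subset B$ gives
$$|G_B(x,u)|\le2N|B|\,\|G_{B^i}\|\,2^{-\ell}\|G_B\|\le2N|B|\,2^{-\ell/2}.$$
This proves (8) with $\zeta=\delta\zeta_0$. ∎

From now on $\zeta$ is the exponent of Proposition 3.

**Corollary 4.** *Let $X$ be a box, $x\in X$, and let $a\in\mathbb Z$ satisfy $a-1-\max x\ge\operatorname{diam}x$. Then for $r\ge0$,*
$$\sum_{\substack{u\in X:\ \max u=a-1\\ \operatorname{diam}u\ge r}}\tau_{X^{<a}}(x,u)\le Ce^{-cr^\zeta}.$$
*The mirror-image statement holds for $X^{>a}$.*

*Proof.* The set $X^{<a}$ is a box. For $u$ in the sum, $|x-u|\ge a-1-\max x\ge\operatorname{diam}x$. Hence
$$d:=\operatorname{diam}u\le\operatorname{diam}x+2|x-u|\le3|x-u|.$$
By Proposition 3 the term is at most $Ce^{-c(d/3)^\zeta}$. At most $(d+1)^N$ configurations have maximum $a-1$ and diameter $d$. Sum over $d\ge r$. ∎

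## 4. Decay for clusters without a small parameter

The next lemma compares the mean of a bounded holomorphic function with its value at infinity, in terms of its variance.

**Lemma 5.** *Let $f$ be holomorphic in $\{\operatorname{Im}z>0\}$ and continuous in $\{\operatorname{Im}z\ge0\}$. Suppose that*
$$|f|\le1,\qquad |f(it)-1|\le M/t\quad(t>0).$$
*Let $V$ be a real random variable with density at most $K$. Put $d=\mathbb Ef(V)$ and $\sigma^2=\mathbb E|f(V)-d|^2$. Then for every $\lambda>0$,*
$$|1-d|\le e^{\lambda+1/2}\sigma+\sqrt{\pi KM/\lambda}.$$

*Proof.* Assume $\epsilon:=|1-d|>0$. Define
$$g=\frac{f-1}{1-d},\qquad h=1+g=\frac{f-d}{1-d},\qquad F=h\exp\Big(-g-\frac{1-f}{\epsilon^2}\Big).$$
Since $|f|\le1$, we have $|1-f|^2\le2\operatorname{Re}(1-f)$. Thus
$$\operatorname{Re}\Big(g+\frac{1-f}{\epsilon^2}\Big)\ge\operatorname{Re}g+\frac{|g|^2}2=\frac{|h|^2-1}2,$$
and so
$$|F|\le|h|\,e^{(1-|h|^2)/2}\le\min\big(1,\ e^{1/2}|h|\big).\tag{10}$$

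As $t\to\infty$, $g(it)=O(1/t)$. Also $\log|(1+g)e^{-g}|=O(|g|^2)$ for small $g$. Therefore
$$-\log|F(it)|\le\frac M{\epsilon^2t}+O(t^{-2}).$$
The Poisson–Jensen inequality for the bounded holomorphic function $F$ reads
$$\frac1\pi\int_{\mathbb R}\frac{t}{t^2+v^2}\big(-\log|F(v)|\big)\,dv\le-\log|F(it)|.$$
The integrand is nonnegative by (10). Multiply by $t$ and let $t\to\infty$. Monotone convergence gives
$$\int_{\mathbb R}\big(-\log|F(v)|\big)\,dv\le\frac{\pi M}{\epsilon^2}.$$
By the density bound, Jensen's inequality and (10),
$$e^{-\pi KM/\epsilon^2}\le e^{\mathbb E\log|F(V)|}\le\mathbb E|F(V)|\le e^{1/2}\sigma/\epsilon.$$
So either $\epsilon^2\le\pi KM/\lambda$ or $\epsilon\le e^{\lambda+1/2}\sigma$. ∎

For a positive integer $L$, call an ordered pair $(x,y)$ *$L$-admissible* if
$$\operatorname{diam}x\le L/4,\qquad \operatorname{diam}y\le L/4,\qquad \max y-\min x\ge L.$$
Such a pair satisfies $\min y-\max x\ge L/2$.

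Let $\beta(L)$ be the supremum of $\tau_X(x,y)$ over all $N$-particle models with the given $K$ and $w$, all real energies, all boxes $X$ and all $L$-admissible pairs in $X$. It is finite by Lemma 2.

**Proposition 6.** *For $L\ge16$, $\beta(L)\le C(\log L)^{-1/32}$.*

*Proof.* Let $(x,y)$ be $L$-admissible in a box $X$. Define
$$\mathcal A=\{a\in\mathbb Z:\ \max x+1+L/4\le a<\max x+L/2\}.$$
Then $|\mathcal A|\ge L/4-2\ge L/8$. Each $a\in\mathcal A$ satisfies $a<\min y$ and the hypothesis of Corollary 4. Let $\mathcal F_a$ be the $\sigma$-algebra generated by $(V_k)_{k\le a}$.

We use the Cayley transform $\chi(m)=(1-im)/(1+im)$. It has modulus $1$ on $\mathbb R$. For $m,m'$ in the closed lower half-plane, $|\chi(m)|\le1$ and
$$|\chi(m)-\chi(m')|=\frac{2|m-m'|}{|1+im|\,|1+im'|}\le2|m-m'|.\tag{11}$$

Let $Y$ be either $X$ or $X\setminus\{y\}$. In both cases $Y^{<a}=X^{<a}$ for $a\in\mathcal A$. Define
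$$\Phi_Y=\chi\big(G_Y(x,x)\big),\qquad \Psi_a=\chi\big(G_{X^{<a}}(x,x)\big).$$
Both have modulus $1$, and $\Psi_a$ is $\mathcal F_{a-1}$-measurable.

*Step 1: choice of the site $a$.* Put
$$\sigma_{Y,a}^2=\mathbb E\Big[\big|\mathbb E[\Phi_Y|\mathcal F_a]-\mathbb E[\Phi_Y|\mathcal F_{a-1}]\big|^2\ \Big|\ \mathcal F_{a-1}\Big].$$
Martingale increments are orthogonal, so $\sum_a\mathbb E\sigma_{Y,a}^2\le1$. Hence there is a deterministic $a\in\mathcal A$ such that
$$\mathbb E\sigma_{Y,a}^2\le16/L\qquad\text{for both choices of }Y.\tag{12}$$
Fix this $a$.

*Step 2: dependence on $V_a$.* By (3)–(5), $G_Y(x,x)=m(V_a)$, where
$$m(z)=G_{X^{<a}}(x,x)+\langle b,(S+z)^{-1}b\rangle,\qquad b=n_a^{-1/2}PTG_{X^{<a}}\delta_x.$$
The vector $b$ is $\mathcal F_{a-1}$-measurable, and $S$ does not depend on $V_a$.

A configuration $u\in X^{<a}$ can have a neighbour in $Y_a$ only if $\max u=a-1$. Thus $\|b\|\le2N\sum_{\max u=a-1}|G_{X^{<a}}(x,u)|$. Corollary 4 with $r=0$ gives
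$$\mathbb E\|b\|^{1/2}\le C.\tag{13}$$

For $\operatorname{Im}z>0$ we have
$$\operatorname{Im}m(z)\le0,\qquad |m(z)-G_{X^{<a}}(x,x)|\le\|b\|^2/\operatorname{Im}z.$$
In particular $\chi(m(z))$ is a rational function bounded by $1$ in the upper half-plane, so it extends continuously to $\mathbb R$.

*Step 3: comparison with the line cut at $a$.* Fix $(V_k)_{k<a}$ outside a null set, and define
$$f(z)=\overline{\Psi_a}\int\chi(m(z))\,d\mathbb P\big((V_k)_{k>a}\big).$$
By dominated convergence, $f$ is holomorphic in the upper half-plane, continuous on its closure and bounded by $1$. By (11) and Step 2, $|f(it)-1|\le2\|b\|^2/t$.

By independence, $f(V_a)=\overline{\Psi_a}\,\mathbb E[\Phi_Y|\mathcal F_a]$. With respect to $V_a$, this has mean $d=\overline{\Psi_a}\,\mathbb E[\Phi_Y|\mathcal F_{a-1}]$ and variance $\sigma_{Y,a}^2$. Since $|\Phi_Y|=|\Psi_a|=1$,
$$\mathbb E\big[|\Phi_Y-\Psi_a|^2\,\big|\,\mathcal F_{a-1}\big]=2\operatorname{Re}(1-d)\le2|1-d|.$$
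Apply Lemma 5 with $M=2\|b\|^2$. Using also $|1-d|\le2$ and $\min(2,s)\le\sqrt{2s}$, we get
$$|1-d|\le e^{\lambda+1/2}\sigma_{Y,a}+C\lambda^{-1/4}\|b\|^{1/2}.$$
Take expectations, use (12) and (13), and choose $\lambda=\frac14\log L$. This gives
$$\mathbb E|\Phi_Y-\Psi_a|^2\le CL^{-1/4}+C(\log L)^{-1/4}.$$
The variable $\Psi_a$ is the same for both choices of $Y$. Hence
$$\mathbb E|\Phi_X-\Phi_{X\setminus\{y\}}|^2\le C(\log L)^{-1/4}.\tag{14}$$

*Step 4: the off-diagonal entry.* By (2) and the equality in (11),
$$|G_X(x,y)|^2\le|\Phi_X-\Phi_{X\setminus\{y\}}|\;|G_X(y,y)|\,\big(1+|G_X(x,x)|\big)\big(1+|G_{X\setminus\{y\}}(x,x)|\big).$$
Raise this to the power $1/4$ and apply Hölder's inequality with exponents $8,\frac{24}7,\frac{24}7,\frac{24}7$. The last three factors enter through moments of order $6/7$, which Lemma 2 bounds. With (14),
$$\tau_X(x,y)\le C\big(\mathbb E|\Phi_X-\Phi_{X\setminus\{y\}}|^2\big)^{1/8}\le C(\log L)^{-1/32}.\qquad∎$$

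## 5. Proof of Theorem 1(a)

The slow decay in Proposition 6 is enough because the prefactor in the next inequality does not depend on $L$.

**Lemma 7.** *There are $C_1\ge1$ and $c_1>0$ such that for all integers $L,r$ with $1\le r\le L/4$,*
$$\beta(2L+2)\le C_1r^{2N}\beta(L)^2+C_1e^{-c_1r^\zeta}.$$

*Proof.* Let $(x,y)$ be $(2L+2)$-admissible in a box $X$. Then $|x-y|\ge L$. If either diameter exceeds $L/4$, Proposition 3 gives $\tau_X(x,y)\le Ce^{-cr^\zeta}$.

Otherwise put $a=\min x+L+1$. Then
$$(a-1)-\min x=L,\qquad \max y-(a+1)\ge L.$$
So $x\in X^{<a}$ and $y\in X^{>a}$, and Corollary 4 applies on both sides of $a$. By (4) and (5),
$$G_X(x,y)=\sum G_{X^{<a}}(x,u)\,G_X(u',q')\,G_{X^{>a}}(q,y).$$
The sum runs over $u\sim u'$ and $q\sim q'$ in $X$ with $\max u=a-1$, $\min q=a+1$ and $u',q'\in X_a$.

The two outer factors depend only on $(V_k)_{k<a}$ and on $(V_k)_{k>a}$, respectively. Both $u'$ and $q'$ have a particle at $a$, so $\mathbb E_{\{a\}}|G_X(u',q')|^{1/2}\le C$ by Lemma 2. Averaging over $V_a$ first and then using independence,
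$$\tau_X(x,y)\le C\Big(\sum_{\max u=a-1}\tau_{X^{<a}}(x,u)\Big)\Big(\sum_{\min q=a+1}\tau_{X^{>a}}(q,y)\Big).$$

In the first sum at most $r^N$ terms have $\operatorname{diam}u<r$, and for each of them $(x,u)$ is $L$-admissible. Corollary 4 bounds the remaining terms. The first sum is therefore at most $r^N\beta(L)+Ce^{-cr^\zeta}$. The same argument, applied to the pairs $(q,y)$, gives the same bound for the second sum. ∎

For positive integers $r_0,L_0$ to be chosen, set
$$r_k=2^kr_0,\qquad L_{k+1}=2L_k+2,\qquad p_k=C_1r_k^{2N},\qquad\gamma_k=2p_{k+1}\beta(L_k).$$
First choose $r_0$ so large that
$$2C_1p_{k+2}\,e^{-c_1r_k^\zeta}\le\tfrac12\exp\big(-2^{\zeta(k+1)}\big)\qquad\text{for all }k\ge0.$$
This is possible: for large $r_0$ the left side is at most $\frac12e^{-c_1r_k^\zeta/2}$, and $c_1r_0^\zeta/2\ge2$. Then use Proposition 6 to choose $L_0\ge4r_0$ with $\gamma_0\le e^{-1}$.

We have $r_k\le L_k/4$ and $p_kp_{k+2}=p_{k+1}^2$. Lemma 7 therefore gives
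$$\gamma_{k+1}\le\tfrac12\gamma_k^2+\tfrac12\exp\big(-2^{\zeta(k+1)}\big).$$
Since $\zeta\le1$, induction on $k$ yields
$$\beta(L_k)\le\gamma_k\le\exp(-2^{\zeta k}),\qquad\text{where } L_k=2^k(L_0+2)-2.\tag{15}$$

Now let $x,y$ be any points of a box $X$. If $|x-y|<L_0$, Lemma 2 gives (a). Otherwise choose $k$ with $L_k\le|x-y|<L_{k+1}$. If either diameter exceeds $L_k/4$, apply Proposition 3 with $r=L_k/4$. If not, one of $(x,y)$ and $(y,x)$ is $L_k$-admissible, and (15) applies.

In each case $\tau_X(x,y)\le Ce^{-c|x-y|^\zeta}$. This completes the induction on $N$ and proves (a). ∎

## 6. Proof of Theorem 1(b) and (c)

For $x,y\in\mathbb Z^N$ put $D=d_S(x,y)$ and $\ell=\lfloor D/(4N)\rfloor$. In the next two statements assume $\ell\ge1$, and let $X=B_\ell(x)$ and $Y=B_\ell(y)$.

We first show that the spectra of $H_X$ and $H_Y$ are unlikely to be close. The idea of using a region in which the two boxes have different particle numbers is due to Chulaevsky; see [7, 8]. Counting roots of a polynomial lets us use it for any bounded densities.

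**Lemma 8.** *For every $\eta>0$,*
$$\mathbb P\big(\operatorname{dist}(\operatorname{spec}H_X,\operatorname{spec}H_Y)\le\eta\big)\le4NK(2\ell+1)^{2N+1}\eta.$$

*Proof.* Let $x_{(j)}$ and $y_{(j)}$ be the coordinates in nondecreasing order. After possibly exchanging $x$ and $y$, there is $j$ with $y_{(j)}-x_{(j)}\ge D$.

The particles of $x$ and $y$ divide $[x_{(j)},y_{(j)}]$ into at most $2N-1$ intervals. The midpoint $p$ of the longest one is at distance more than $\ell$ from all these particles. So the number of particles to the left of $p$ is constant on $X$, where it is at least $j$. It is also constant on $Y$, where it is at most $j-1$.

Let $\Lambda$ be the set of sites $a<p$ within distance $\ell$ of a particle of $x$ or $y$. Then $|\Lambda|\le2N(2\ell+1)$. On $\ell^2(X)\otimes\ell^2(Y)$, which has dimension $n=(2\ell+1)^{2N}$, define
$$M=H_X\otimes1-1\otimes H_Y,\qquad M_a=\frac{\partial M}{\partial V_a}=n_a\otimes1-1\otimes n_a.$$
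The eigenvalues of $M$ are the differences of eigenvalues of $H_X$ and $H_Y$. By the choice of $p$, $\sum_{a\in\Lambda}M_a$ is a positive integer multiple of the identity. The probability in question is thus at most
$$\mathbb E\operatorname{tr}1_{[-\eta,\eta]}(M)\le\sum_{a\in\Lambda}\mathbb E\operatorname{tr}\big(M_a1_{[-\eta,\eta]}(M)\big).\tag{16}$$

Fix $a$ and all variables except $v=V_a$. By Rellich's theorem, the eigenvalues $\lambda_1(v),\dots,\lambda_n(v)$ of $M(v)$ and an orthonormal eigenbasis can be chosen real analytic in $v$. The trace on the right of (16) equals $\sum_i\lambda_i'(v)1_{[-\eta,\eta]}(\lambda_i(v))$. By change of variables, its average over $V_a$ is at most
$$K\sum_i\int_{\mathbb R}|\lambda_i'(v)|\,1_{[-\eta,\eta]}(\lambda_i(v))\,dv=K\int_{-\eta}^\eta\#\{(i,v):\lambda_i(v)=t\}\,dt.$$

If $t\notin\operatorname{spec}M(0)$, then $\prod_i(\lambda_i(v)-t)=\det(M(v)-t)$ is a nonzero polynomial in $v$ of degree at most $n$. Its order of vanishing at any $v$ is at least the number of $i$ with $\lambda_i(v)=t$. So the last integrand is at most $n$ for all but finitely many $t$.

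Each term on the right of (16) is therefore at most $2Kn\eta$, and the lemma follows. ∎

By a *solution at energy $E$* we mean any function $\psi$ on $\mathbb Z^N$ satisfying the difference equation $H\psi=E\psi$.

**Proposition 9.** *Let $I$ be a bounded interval. Put $\eta=e^{-c_0\ell^\zeta/7}$, where $c_0$ is the decay constant obtained in (a). There is an event $\mathcal B_I(x,y)$ with*
$$\mathbb P\big(\mathcal B_I(x,y)\big)\le C(1+|I|)e^{-cD^\zeta}$$
*outside which the following holds. For every $E\in I$ there is $z\in\{x,y\}$ such that every solution at energy $E$ satisfies*
$$|\psi(z)|\le2\eta\sum_{|u-z|=\ell+1}|\psi(u)|.\tag{17}$$

*Proof.* For $z\in\{x,y\}$ let
$$F_z(E)=\max_{|u-z|=\ell}|G_{B_\ell(z)}(z,u;E)|,$$
with $F_z=\infty$ at eigenvalues of $H_{B_\ell(z)}$. Let $I^+=I+[-1,1]$. By (a), Markov's inequality and Fubini's theorem,
$$\mathbb E\operatorname{Leb}\{E\in I^+:F_z(E)>\eta\}\le C|I^+|(2\ell+1)^N\eta^{13/2}.$$

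Let $\mathcal B_I(x,y)$ be the event that this Lebesgue measure is at least $\eta^3$ for some $z\in\{x,y\}$, or that the spectra of $H_X$ and $H_Y$ are within distance $4\eta$. Markov's inequality and Lemma 8 give the stated probability bound.

Suppose the event does not occur, and let $E\in I$. For some $z\in\{x,y\}$, $E$ is at distance at least $2\eta$ from $\operatorname{spec}H_{B_\ell(z)}$. There is also $E'\in I^+$ with $|E'-E|\le\eta^3$ and $F_z(E')\le\eta$. By the resolvent identity,
$$\|G_{B_\ell(z)}(E)-G_{B_\ell(z)}(E')\|\le\frac{\eta^3}{2\eta\cdot\eta}\le\eta.$$
Thus $F_z(E)\le2\eta$. Every solution satisfies
$$\psi(z)=-\sum_{\substack{u\in B_\ell(z),\ u'\notin B_\ell(z)\\u\sim u'}}G_{B_\ell(z)}(z,u;E)\,\psi(u').$$
Each $u'$ occurs at most once in this sum, so (17) follows. ∎

**Proof of (b).** We recall the standard fact that spectrally almost every energy has a nonzero polynomially bounded solution. Let $\mu_{xy}$ be the spectral measures of $H$ for the pairs $\delta_x,\delta_y$, and put
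$$\nu=\sum_x(1+|x|)^{-N-1}\mu_{xx},\qquad k_E(x,y)=\frac{d\mu_{xy}}{d\nu}(E).$$
For $\nu$-almost every $E$, each $k_E(\cdot,y)$ is a solution, and
$$|k_E(x,y)|^2\le k_E(x,x)k_E(y,y),\qquad \sum_x(1+|x|)^{-N-1}k_E(x,x)=1.$$
These solutions are therefore polynomially bounded and not all zero.

Since $d_S(x,y)\ge|y|-|x|$, Proposition 9 and the Borel–Cantelli lemma give an event of probability one on which the following holds. For every $x$ and every positive integer $n$, only finitely many of the events $\mathcal B_{[-n,n]}(x,y)$ occur. We work on this event.

Let $\psi\ne0$ be a polynomially bounded solution at an energy $E\in[-n,n]$. Fix $x$ with $\psi(x)\ne0$. For all sufficiently large $|y|$, (17) holds with $z=x$ or $z=y$. In either case its right side is at most $C_\psi e^{-c|y|^\zeta}$, with $c$ independent of $\psi$.

For large $|y|$ this excludes $z=x$. Hence $|\psi(y)|\le C_\psi e^{-c|y|^\zeta}$ for all $y$, after enlarging $C_\psi$.

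This applies in particular to every eigenfunction. It also shows that $\nu$-almost every $E$ is an eigenvalue. There are only countably many eigenvalues, so the spectrum is pure point. ∎

**Proof of (c).** We always have $Q_I\le1$, so we may assume $\ell\ge1$. By (b) there is an orthonormal eigenbasis $(\psi_k)$ with eigenvalues $E_k$, and
$$Q_I(x,y)\le\sum_{k:\,E_k\in I}|\psi_k(x)||\psi_k(y)|.$$
Outside $\mathcal B_I(x,y)$, apply (17) to one factor of each term. Since $\sum_k|\psi_k(u)||\psi_k(u')|\le1$ for all $u,u'$, we obtain $Q_I(x,y)\le4\eta(2\ell+3)^N$. Thus
$$\mathbb E\,Q_I(x,y)\le4\eta(2\ell+3)^N+\mathbb P\big(\mathcal B_I(x,y)\big)\le C(1+|I|)e^{-cD^\zeta}.\tag{18}$$

Finally assume $\sup_a\mathbb E|V_a|^\kappa<\infty$, where we may take $\kappa\le1$. Since $\|H\delta_x\|\le C+\sum_j|V_{x_j}|$, the moments $\mathbb E\|H\delta_x\|^\kappa$ are bounded uniformly in $x$. For $R\ge1$,
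$$Q_{\mathbb R\setminus[-R,R]}(x,y)\le\|1_{\mathbb R\setminus[-R,R]}(H)\delta_x\|\le\min\big(1,\|H\delta_x\|/R\big)\le\big(\|H\delta_x\|/R\big)^\kappa.$$
Together with (18), this gives
$$\mathbb E\,Q_{\mathbb R}(x,y)\le CRe^{-cD^\zeta}+C'R^{-\kappa}.$$
Choosing $R=e^{cD^\zeta/2}$ completes the proof of Theorem 1. ∎
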